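\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Esc}{\mathrm{Esc}}
\newcommand{\fr}{\mathrm F}
\newcommand{\co}{\mathrm{coef}}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\Var}{\mathbf{Var}}

\title{The Complexity of Learning Gaussians\\ under Unknown Convex Truncation}
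\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider estimating a $d$-dimensional Gaussian from samples that are recorded only if they fall in an unknown convex set of constant mass. The best known algorithms reach accuracy $\eps$ in time $d^{\sqrt d\,\poly(1/\eps)}$. We show that the sample complexity and the time complexity of this task are both
\[
\exp\Big(\widetilde\Theta\big(d^{1/3}\log^{2/3}(1/\eps)\big)\Big)
\]
for all $\eps$ between $2^{-d}$ and a small constant. Our upper and lower bounds differ by a factor $O(\log^2 d)$ in the exponent. The algorithm recovers an arbitrary mean and covariance, from far fewer samples than are needed to learn the truncation set. The lower bound applies to every estimator, even if the covariance is the identity and $99\%$ of the mass survives. The same construction shows that a dependence exponential in $1/\eps^2$ is unavoidable for convex sets of bounded Gaussian surface area, in high enough dimension and for all algorithms.
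\end{abstract}

\section{Introduction}

A data set is \emph{truncated} if the only draws that get recorded are those landing in some set $S$. Removing the resulting bias is one of the oldest problems in statistics; see \cite{Coh91} for its history. Its basic high-dimensional form asks for the parameters of $\cN(\mu,\Sigma)$, given samples conditioned on a set $S\subseteq\R^d$ of mass at least a constant $\alpha$. With a membership oracle for $S$, this can be done to accuracy $\eps$ in time $\poly(d/\eps)$, while for an unknown and arbitrary $S$ it cannot be done at all \cite{DGTZ18}.

Later work has asked which assumptions on an unknown $S$ help, and by how much. If $S$ has Gaussian surface area $\Gamma$, then time $d^{\Gamma^2\poly(1/\eps)}$ suffices. This was shown by \cite{KTZ19} for diagonal $\Sigma$ and by \cite{LMZ24} in general. The Statistical Query (SQ) lower bound of \cite{DKPZ24}, which is the starting point of this paper, shows that $d^{\poly(1/\eps)}$ is necessary in that model for a family of non-convex sets with $\Gamma=O(1)$. Polynomial time is achievable for halfspaces and axis-aligned boxes \cite{LMZ24,LSSW26}, and, by very recent work, whenever the boundary of $S$ lies in an algebraic hypersurface of bounded degree \cite{VW26}.

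The main nonparametric family in this literature is that of \emph{convex sets}. It describes data that must pass any number of unknown linear or convex admission criteria. Convex sets have infinite VC dimension and need not have an algebraic boundary. Their surface area is $O(d^{1/4})$ \cite{Bal93}, which gives the running time $d^{\sqrt d\,\poly(1/\eps)}$ of \cite{KTZ19,LMZ24}. To our knowledge, this bound has not been improved, and no super-polynomial lower bound was known. Related problems point in opposite directions. The surface area bound is tight \cite{Naz03}, and learning a convex set takes $2^{\Omega(\sqrt d)}$ samples \cite{KOS08}. On the other hand, $O(d)$ samples suffice to detect that a known Gaussian has lost a constant fraction of its mass to a convex truncation \cite{DNS23}. We therefore ask:
\begin{center}
\emph{How many samples, and how much time, does it take to learn a Gaussian\\ that has been truncated to an unknown convex set?}
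\end{center}
We answer both parts of this question, in terms of both $d$ and $\eps$, up to a factor $O(\log^2 d)$ in the exponent.

\subsection{Our Results}

Throughout, $\alpha\in(0,1)$ is an arbitrary fixed constant. Hidden constants may depend on $\alpha$, and $d$ is assumed to be sufficiently large in terms of $\alpha$. We write $G|_K$ for a distribution $G$ conditioned on a set $K$. We use the standard affine-invariant notion of error.

\begin{definition}[Accuracy]
The Gaussian $\cN(\hat\mu,\hat\Sigma)$ is an \emph{$\eps$-accurate estimate} of $\cN(\mu,\Sigma)$ if $|\Sigma^{-1/2}(\hat\mu-\mu)|\le\eps$ and $\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_\fr\le\eps$.
\end{definition}

\begin{theorem}[Algorithm for Convex Truncation]\label{thm:upper}
Let $2^{-d}\le\eps\le1/2$. Let $G=\cN(\mu,\Sigma)$ be an unknown Gaussian on $\R^d$ with $\Sigma\succ0$, and let $K$ be an unknown convex set with $G(K)\ge\alpha$. There is an algorithm that, given samples from $G|_K$, outputs an $\eps$-accurate estimate of $G$ with probability at least $0.9$. Its sample complexity and running time are
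\[
\exp\Big(O\big(d^{1/3}\log^{2/3}(1/\eps)\,\log^2 d\big)\Big).
\]
\end{theorem}

\begin{theorem}[Matching Lower Bound]\label{thm:lower}
There is $c=c(\alpha)>0$ such that the following holds for $2^{-d}\le\eps\le c$. Suppose that an estimator, given $m$ samples from $\cN(\mu,I)|_K$, outputs $\hat\mu$ with $|\hat\mu-\mu|\le\eps$ with probability at least $2/3$, for every $\mu$ and every convex $K$ of mass at least $\alpha$. Then
\[
m\ge\exp\big(c\,d^{1/3}\log^{2/3}(1/\eps)\big).
\]
\end{theorem}

Theorem~\ref{thm:upper} improves the earlier exponent in two ways: $\sqrt d$ becomes $d^{1/3}$, and $\poly(1/\eps)$ becomes $\log^{2/3}(1/\eps)$. For instance, at $\eps=1/d$ the earlier bound exceeds $2^d$, while ours is $\exp(\widetilde O(d^{1/3}))$. Theorem~\ref{thm:lower} shows that neither $1/3$ nor $2/3$ can be lowered. At constant accuracy, the three basic tasks under convex truncation are now separated. Detection takes $\Theta(d)$ samples, parameter estimation takes $\exp(\widetilde\Theta(d^{1/3}))$, and learning the set takes $\exp(\widetilde\Theta(d^{1/2}))$.

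The hard sets can also be given bounded surface area.

\begin{theorem}[Lower Bound under Bounded Surface Area]\label{thm:gsa}
There are $c,\Gamma_0>0$, depending only on $\alpha$, such that the following holds for $0<\eps\le c$. If the estimator in Theorem~\ref{thm:lower} is only required to succeed on convex sets of Gaussian surface area at most $\Gamma_0$, then still $m\ge\exp(c\min\{\eps^{-2},d^{1/3}\})$.
\end{theorem}

This complements \cite{DKPZ24}. There, the exponential dependence on $1/\eps$ is a computational barrier, for a family on which polynomially many samples suffice. Here it is an information-theoretic barrier, and it persists under convexity. The earlier sample lower bounds in \cite{KTZ19,VW26} concern other families, namely sets of surface area $O(d)$ and polynomial threshold functions.

\subsection{Overview of Techniques}

\paragraph{Shrinking the Gaussian.}
The boundary of a convex set can be very rough at the radius where the Gaussian is concentrated, but it cannot be rough at many radii at once. Indeed, a random walk that leaves a convex set has probability $\Omega(1/\sqrt k)$ of staying behind a separating hyperplane for $k$ steps. So a $k$-step walk leaves the set only $O(\sqrt k)$ times on average. It follows that if we reduce the covariance by a random factor $1-\Theta(s)$, then $K$ becomes stable under additive noise of variance $s$. This statement has no dependence on the dimension. It is related in spirit to bounds on surface area in terms of dilations \cite{Naz03,NP25}.

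We can simulate the shrunken Gaussian, truncated to the same $K$, by rejection sampling with weight $e^{-\Theta(s)|x|^2}$. This costs only $e^{O(s^2d)}$, because $|x|^2$ fluctuates by about $\sqrt d$. A set that is stable at scale $s$ will be handled with polynomials of degree about $\log(1/\eps)/s$. Balancing $s^2d$ against $\log(1/\eps)/s$ gives the exponent $d^{1/3}\log^{2/3}(1/\eps)$.

\paragraph{A semidefinite program.}
Integration by parts relates the moments of $G|_K$ to the parameters of $G$, up to a boundary term. Existing methods use test functions that make this term vanish \cite{LP15,LKW22,FGS25,VW26}. For a general convex set no such polynomial exists. We use instead that the boundary term of the radial vector field has a known \emph{sign}. For the constant test function this is the nonnegativity of total convex influence \cite{DNS22}. Imposing the sign condition for all squares of low-degree polynomials gives a semidefinite program in the parameters. Noise stability provides a polynomial that is close to $1$ on most of $K$ and tiny outside $K$, and this forces the optimum to be $1/\poly(d)$-accurate.

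Using this program for accuracy $\eps$ would need degree $\log^2(1/\eps)/s$ in our analysis, which is too large. So we finish differently. We estimate the Hermite expansion of a smoothed density, in the manner of \cite{KTZ19}, and threshold it. The resulting set may miss a constant fraction of $K$, but by convexity it has almost no mass outside $K$. We then run the algorithm of \cite{DGTZ18} with this set as the known truncation.

\paragraph{The lower bound.}
Cutting $e^{\Theta(r^2)}$ random caps from a convex body, as in Nazarov's polytope \cite{Naz03} (see also \cite{CDN24}), acts on any sample of size $e^{o(r^2)}$ like independent random deletion of points. Eldan \cite{Eld11} used Poisson cap deletions with matching expected densities to prove a lower bound for volume estimation. We follow that plan, with curved caps whose deletion rate exactly cancels a shift of the mean. Convexity forces the deletion rate to decay by a constant factor whenever $|x|$ decreases by a relative amount $1/r^2$. We show that the cancellation can nevertheless be maintained throughout a shell of relative width $\Theta(\log(1/\eps)/r^2)$. Seeing a point below this shell takes $\exp(\Omega(d\log^2(1/\eps)/r^4))$ samples. Balancing this against $e^{\Theta(r^2)}$ gives the same exponent as the algorithm.

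\section{Preliminaries}

\noindent{\bf Basic Notation.}
We write $|x|$ for the Euclidean norm, $\gamma=\cN(0,I)$, and $\phi$ and $\bar\Phi$ for the density and the upper tail of $\cN(0,1)$. The letter $Z$ denotes a standard Gaussian vector independent of everything else. Convex sets are taken to be closed, which does not change their mass. Running times are in the real-arithmetic model. The \emph{Gaussian surface area} of $K$ is $\liminf_{\eta\to0}G(K^\eta\setminus K)/\eta$, where $K^\eta$ is the $\eta$-neighborhood of $K$ and $G$ is the target Gaussian.

Let $G_{A,b}=\cN(A^{-1}b,A^{-1})$, which has density proportional to $\exp(b\cdot x-x^\top Ax/2)$. For $R\ge1$, we call it \emph{$R$-conditioned} if $I/R\preceq A\preceq RI$ and $|b|\le R$. The next two facts are standard (cf.\ \cite{DGTZ18}), and are proved in Appendix~\ref{app}.

\begin{fact}\label{fact:param}
Let $G=G_{A,b}$ be $R$-conditioned, let $G'=G_{A',b'}$, and let $\eta$ be small enough in terms of $R$. If $\|A'-A\|_\fr+|b'-b|\le\eta$, then $G'$ is an $O_R(\eta)$-accurate estimate of $G$, and $d_{\rm TV}(G,G')=O_R(\eta)$. Conversely, if $G'$ is $\eta$-accurate, then $\|A'-A\|_\fr+|b'-b|=O_R(\eta)$.
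\end{fact}

\begin{fact}\label{fact:precond}
Let $K$ be convex with $G(K)\ge\alpha$. From $O(d^2)$ samples of $G|_K$ one can compute, in polynomial time and with probability $0.99$, affine coordinates in which $0\in K$, the Gaussian $G=G_{A,b}$ is $R$-conditioned, and $\|A-I\|_\fr\le R$. Here $R$ depends only on $\alpha$.
\end{fact}

\noindent{\bf Polynomials in Gaussian Space.}
See \cite{OD14} for background. Let $H_J$, for $J\in\mathbb N^d$, be the Hermite polynomials, orthonormal under $\gamma$.

\begin{fact}\label{fact:poly}
Let $\|\cdot\|_p$ denote the $L^p(G)$ norm for a Gaussian $G$, and let $f$ be a polynomial of degree at most $D$, where $D\ge1$.
\begin{enumerate}[label=(\alph*),leftmargin=*,itemsep=0pt]
\item (Hypercontractivity) $\|f\|_p\le(p-1)^{D/2}\|f\|_2$ for $p\ge2$.
\item If $q$ has degree at most $k$, then $\|qf\|_2\le e(2D+1)^{k/2}\|q\|_2\|f\|_2$.
\item If $G$ is $R$-conditioned, then $\|\partial_if\|_2\le\sqrt{RD}\,\|f\|_2$.
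\item {\rm\cite{CW01}} If $q$ has degree at most $2$ and $\|q\|_2=1$, then $G(|q|\le t)=O(\sqrt t)$.
\end{enumerate}
\end{fact}
Item (b) follows from (a) and H\"older's inequality with exponents $2D+2$ and $2+2/D$. Item (c) follows from $\E_\gamma|\nabla f|^2\le D\E_\gamma f^2$ by a change of variables.

For a bounded function $f$ and $\sigma\in(0,1]$, let $W_\sigma f(x)=\E f(x+\sigma Z)$ and $\rho=(1+\sigma^2)^{-1/2}$. If $X\sim\gamma$ and $Y=X+\sigma Z$, then $X$ and $\rho Y$ are $\rho$-correlated standard Gaussians. Hence
\begin{equation}\label{eq:hermite}
\E_\gamma[H_J\,W_\sigma f]=\rho^{|J|}\,\E[f(Y)H_J(\rho Y)].
\end{equation}
By Parseval's identity, the degree-$D$ part of the Hermite expansion of $W_\sigma f$ therefore satisfies
\begin{equation}\label{eq:tail}
\|W_\sigma f-(W_\sigma f)^{\le D}\|_{L^2(\gamma)}\le\rho^D\|f\|_\infty\le e^{-\sigma^2D/4}\|f\|_\infty .
\end{equation}

\noindent{\bf Known Truncation.} We use the following result as a black box.

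\begin{fact}[{\cite[Theorem 1]{DGTZ18}}]\label{fact:known}
Let $G$ be an unknown Gaussian and $S$ a measurable set whose mass $G(S)$ is at least a constant. Given a membership oracle for $S$ and $\widetilde O(d^2/\eps^2)$ samples from $G|_S$, one can compute an $\eps$-accurate estimate of $G$ in time $\poly(d/\eps)$, with probability at least $0.99$.
\end{fact}

\section{Learning Gaussians under Convex Truncation}

This section states four propositions and derives the theorems from them. The propositions are proved in Sections~\ref{sec:shrink}--\ref{sec:hard}.

\subsection{The Algorithm}

The algorithm is organized around the following affine-invariant measure of roughness. Note that the noise is purely additive: the point is not rescaled, as it would be in the usual definition of noise sensitivity.

\begin{definition}[Escape Probability]
For $G=\cN(\mu,\Sigma)$, let
\[
\Esc_\sigma(G,K)=\Pr_{X\sim G}\big[X\in K,\ X+\sigma\Sigma^{1/2}Z\notin K\big].
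\]
\end{definition}

The first step makes the escape probability small, whatever the convex set is.

\begin{proposition}[Random Shrinking]\label{prop:shrink}
For all constants $\delta>0$ and $R\ge1$ there are constants $k\in\mathbb N$ and $0<s_0\le1/(8k)$ with the following property. Let $G_{A,b}$ be $R$-conditioned with $\|A-I\|_\fr\le R$, and let $K\ni0$ be convex with $G_{A,b}(K)\ge\alpha$. For $0<s\le s_0$ and $j\in\{1,\dots,k\}$, put
\[
u_j=\frac{js}{1-js},\qquad \sigma_j^2=\frac{s}{1-js},\qquad G_j=G_{A+u_jI,\,b}.
\]
\begin{enumerate}[leftmargin=*,itemsep=0pt]
\item $G_j(K)\ge\alpha/2$ for every $j$.
\item $\Esc_{\sigma_j}(G_j,K)\le\delta$ for at least $99\%$ of the indices $j$.
\item Given $j$, $m$ and samples from $G_{A,b}|_K$, one can generate $m$ independent samples from $G_j|_K$, up to total variation error $0.01$ in their joint law, in time $\poly(m,d)\,e^{O(s^2d)}$.
\end{enumerate}
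\end{proposition}

The other two steps learn the Gaussian when the escape probability is small. In both of them, $K$ is convex, $G(K)\ge\alpha$, and the algorithm receives samples from $G|_K$. It also knows a value $\sigma\in[d^{-1/2},1/2]$ with $\Esc_\sigma(G,K)\le\delta$, where $\delta=\delta(\alpha)>0$ is a sufficiently small constant.

\begin{proposition}[Coarse Estimate]\label{prop:sdp}
Suppose that $0\in K$ and that $G$ is $R$-conditioned for a known constant $R$. Then a $d^{-4}$-accurate estimate of $G$ can be computed with probability $0.99$ in time $d^{O(\sigma^{-2}\log^2d)}$.
\end{proposition}

\begin{proposition}[Refinement]\label{prop:refine}
Let $4^{-d}\le\eps\le1/2$. Given a $d^{-4}$-accurate estimate of $G$, an $\eps$-accurate estimate can be computed with probability $0.95$ in time $d^{O(\sigma^{-2}\log(d/\eps))}e^{O(\sigma^4d)}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
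Pass to the coordinates of Fact~\ref{fact:precond}, and write $G=G_{A,b}$. Take $k$ and $s_0$ from Proposition~\ref{prop:shrink} with $\delta=\delta(\alpha/2)$. Let
\[
L=\log(1/\eps),\qquad s=\min\{s_0,\ (L/d)^{1/3}\log d\},
\]
and choose $j\in\{1,\dots,k\}$ uniformly at random. Then $1/d\le s\le\sigma_j^2\le2s\le1/4$, and $G_j$ is $2R$-conditioned.

Simulate samples from $G_j|_K$, and run Proposition~\ref{prop:sdp} followed by Proposition~\ref{prop:refine}, with mass parameter $\alpha/2$. This gives a $c\eps$-accurate estimate $G_{\hat A,\hat b}$ of $G_j$, where $c$ is a small constant. Output $G_{\hat A-u_jI,\,\hat b}$. By Fact~\ref{fact:param} applied to $G_j$, we have $\|\hat A-u_jI-A\|_\fr+|\hat b-b|=O(c\eps)$. By the same fact applied to $G$, the output is $\eps$-accurate. The failure probabilities add up to at most $0.09$.

The logarithm of the running time is
\[
O\Big(s^2d+\frac{(L+\log^2d)\log d}{s}\Big).
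\]
The first term is at most $d^{1/3}L^{2/3}\log^2d$. If $s<s_0$, the second term equals $d^{1/3}L^{-1/3}(L+\log^2d)$. If $s=s_0$, it is $O(L\log d+\log^3d)$. Since $\log2\le L\le d$, both expressions are $O(d^{1/3}L^{2/3}\log^2d)$.
\end{proof}

\subsection{The Lower Bounds}

\begin{proposition}[Hard Instances]\label{prop:hard}
There is $C=C(\alpha)\ge2$ with the following property. Let $n=d-1$, and let $r,V,\lambda,\xi>0$ satisfy
\begin{equation}\label{eq:params}
1\le V\le r^2/C,\qquad r^6\le nV^2,\qquad \lambda\le1/C,\qquad \xi\le\lambda e^{-CV}.
\end{equation}
Let $\mu_0=0$ and $\mu_1=\xi e_1$. There are random convex sets $K_0,K_1\subseteq\R^d$ such that:
\begin{enumerate}[leftmargin=*,itemsep=0pt]
\item For $\iota\in\{0,1\}$, with probability at least $0.98$, the set $K_\iota$ has mass at least $\alpha$ and surface area at most $C(1+\lambda r)$ under $\cN(\mu_\iota,I)$.
\item Let $\mathcal D_\iota$ be the law obtained by drawing $K_\iota$ and then $m$ samples from $\cN(\mu_\iota,I)|_{K_\iota}$. If $m\le e^{r^2/C}$, then $d_{\rm TV}(\mathcal D_0,\mathcal D_1)\le0.04$.
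\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:lower} and~\ref{thm:gsa}]
Take $\xi=3\eps$. Under $\mathcal D_\iota$, the estimator lands within $\eps$ of $\mu_\iota$ with probability at least $0.98\cdot\frac23>0.65$. These two events are disjoint, so $d_{\rm TV}(\mathcal D_0,\mathcal D_1)>0.3$, and hence $m>e^{r^2/C}$. It remains to choose the parameters.

For Theorem~\ref{thm:lower}, let $\lambda=1/C$, $V=\log(1/\eps)/C^3$ and $r^2=(nV^2)^{1/3}$. Since $\log(1/\eps)\le n$, we have $V\le n/C^3$, which is equivalent to $V\le r^2/C$. For small $\eps$ we also have $V\ge1$ and $3\eps\le\sqrt\eps/C\le\lambda e^{-CV}$.

For Theorem~\ref{thm:gsa}, let $V=1$, $\lambda=3e^C\eps$ and $r=\min\{1/\eps,n^{1/6}\}$. Then \eqref{eq:params} holds for small $\eps$ and large $d$, and the surface area is at most $\Gamma_0=C(1+3e^C)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:shrink}}\label{sec:shrink}

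We begin with the geometric observation behind the algorithm.

\begin{lemma}\label{lem:walk}
Let $K$ be convex. Let $S_0,\dots,S_k$ be a random walk whose steps are i.i.d.\ centered nondegenerate Gaussians, independent of $S_0$. Then
\[
\sum_{i=1}^k\Pr[S_{i-1}\in K,\ S_i\notin K]\le2\sqrt k .
\]
\end{lemma}

\begin{proof}
Let $E_i$ be the event that $S_{i-1}\in K$ and $S_i,\dots,S_k\notin K$. These events are disjoint. Condition on $S_0,\dots,S_i$ with $S_{i-1}\in K$ and $S_i\notin K$. There is a unit vector $w$ such that $w\cdot(y-S_i)<0$ for all $y\in K$. So $E_i$ occurs if the one-dimensional walk $w\cdot(S_l-S_i)$ is positive for all $i<l\le k$.

By the Sparre Andersen theorem \cite[Chapter XII]{Fel71}, a walk with i.i.d.\ symmetric continuous steps stays positive for $k$ steps with probability $\binom{2k}{k}4^{-k}\ge1/(2\sqrt k)$. Hence $\Pr[E_i]\ge\Pr[S_{i-1}\in K,S_i\notin K]/(2\sqrt k)$. Summing over $i$ proves the lemma.
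\end{proof}

Write $G=G_{A,b}=\cN(\mu,\Sigma)$ and $P=G|_K$. Set $k=\lceil(400/\delta)^2\rceil$ and $t_j=1-js=1/(1+u_j)$. Note that $u_j\le2ks$, which can be made as small as we wish through the choice of $s_0$.

\paragraph{Item 1.}
If $X\sim G$, then $\sqrt{t_j}X$ has law $G_{(1+u_j)A,\sqrt{1+u_j}\,b}$. Since $K$ is convex and contains $0$, this law gives $K$ mass at least $\alpha$. Its parameters differ from those of $G_j$ by $u_j(A-I)$ and $(\sqrt{1+u_j}-1)b$. As $\|A-I\|_\fr\le R$, Fact~\ref{fact:param} gives $G_j(K)\ge\alpha-O(u_j)\ge\alpha/2$.

\paragraph{Item 2.}
Let $G_j'=\cN(\mu,t_j\Sigma)=G_{(1+u_j)A,(1+u_j)b}$. Apply Lemma~\ref{lem:walk} with $S_0\sim G_k'$ and steps $\cN(0,s\Sigma)$. Then $S_{k-j}\sim G_j'$, and the step covariance equals $\sigma_j^2\cdot t_j\Sigma$. Therefore
\[
\sum_{j=1}^k\Esc_{\sigma_j}(G_j',K)\le2\sqrt k .
\]
By Markov's inequality, at least $99\%$ of the terms are at most $200/\sqrt k\le\delta/2$. As in Item 1, $G_j$ and $G_j'$ are within total variation distance $O(u_j)$, and so are their centered versions. We may thus replace both the point and the noise in the definition of the escape probability, which gives $\Esc_{\sigma_j}(G_j,K)\le\Esc_{\sigma_j}(G_j',K)+O(u_j)$. The last term is at most $\delta/2$ when $s_0$ is small.

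\paragraph{Item 3.}
Let $\omega(x)=\exp(-u_j(|x|^2-d)/2)$, so that $P_j=G_j|_K$ has density $\omega/\E_P\omega$ with respect to $P$. For $X_1\sim\cN(a,\nu)$ and $2\theta\nu<1$,
\[
\E e^{\theta X_1^2}=(1-2\theta\nu)^{-1/2}\exp\big(\theta a^2/(1-2\theta\nu)\big).
\]
Diagonalizing $\Sigma$, we get, for all $\theta$ with $|\theta|\le1/(4R)$,
\[
\log\E_Ge^{\theta(|X|^2-d)}\le\theta(\operatorname{tr}\Sigma-d)+O(1+\theta^2d)=O(1+\theta^2d).
\]
The last step uses $|\operatorname{tr}\Sigma-d|\le\sqrt d\,\|\Sigma-I\|_\fr=O(\sqrt d)$. Since $P\le G/\alpha$, there is a known $B=e^{O(1+s^2d)}$ with $\E_P\omega^2\le B$ and $\E_P\omega^{-1}\le B$. The second bound gives $\E_P\omega\ge1/B$.

Let $U=200mB^2$. Then $P_j(\omega>U)\le\E_P[\omega^2]/(U\E_P\omega)\le1/(200m)$. Accept a sample $x\sim P$ with probability $\omega(x)\ind(\omega(x)\le U)/U$. Accepted samples have law $P_j$ conditioned on $\omega\le U$, so $m$ of them are within total variation distance $1/200$ of $m$ samples from $P_j$. Each trial is accepted with probability at least $1/(2BU)$. By Markov's inequality, $400mBU$ trials yield $m$ samples except with probability $1/200$. \qed

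\section{Proof of Proposition~\ref{prop:sdp}}\label{sec:sdp}

Write $G=G_{A,b}=\cN(\mu,\Sigma)$ and $P=G|_K$. In this section $\|\cdot\|_2$ is the $L^2(G)$ norm, and $\|f\|_\co$ is the Euclidean norm of the monomial coefficients of a polynomial $f$. For polynomials $f$ and $g$, define
\[
\mathcal S_g(f)=2f\;x\cdot\nabla f+gf^2,\qquad\text{and let}\qquad g^*(x)=d+b\cdot x-x^\top Ax .
\]
Our goal is to recover $g^*$. The first lemma gives constraints that it satisfies.

\begin{lemma}\label{lem:stein}
For every polynomial $f$,
\[
0\le\E_P[\mathcal S_{g^*}(f)]=-\frac1{G(K)}\E_G[\ind_{K^c}\,\mathcal S_{g^*}(f)].
\]
\end{lemma}

\begin{proof}
Let $p$ be the density of $G$, so that $d+x\cdot\nabla\log p=g^*$. The derivative at $t=1$ of
\[
\int_{tK}f^2p\,dx=\int_Kt^df(tx)^2p(tx)\,dx
\]
equals $\E_G[\ind_K\mathcal S_{g^*}(f)]$. It is nonnegative because $tK$ increases with $t$. The same computation with $\R^d$ in place of $K$ gives $\E_G[\mathcal S_{g^*}(f)]=0$.
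\end{proof}

The second lemma gives test polynomials for which these constraints are nearly tight.

\begin{lemma}\label{lem:cutoff}
For $\eta\in(0,1/2)$ there are a function $\chi:\R^d\to[0,1]$ and a polynomial $h$ of degree at most $D=O(\sigma^{-2}\log^2(1/\eta))$ such that
\[
\chi\le\eta\ \text{ on }K^c,\qquad \E_G[\ind_K(1-\chi)]\le6\delta+\eta,\qquad\|h-\chi\|_2\le\eta .
\]
\end{lemma}

\begin{proof}
The statement is affine invariant, so assume $G=\gamma$. Let $F=W_\sigma\ind_K$. A separating hyperplane shows that $F\le1/2$ on $K^c$. Also $\E_\gamma[\ind_K(1-F)]=\Esc_\sigma(\gamma,K)\le\delta$, so $\gamma(K\cap\{F<5/6\})\le6\delta$.

Let $l=\lceil18\log(1/\eta)\rceil$, and let $Z_1,\dots,Z_l$ be independent standard Gaussians. Define $\chi(x)$ as the probability that at least $2l/3$ of the points $x+\sigma Z_i$ lie in $K$. By Hoeffding's inequality, $\chi\le\eta$ where $F\le1/2$, and $\chi\ge1-\eta$ where $F\ge5/6$. This gives the first two properties.

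The average $\bar Z\sim\cN(0,I/l)$ is independent of the differences $Z_i-\bar Z$. Taking the expectation over these differences first shows that $\chi=W_{\sigma/\sqrt l}\,\Psi$ for some $\Psi:\R^d\to[0,1]$. By \eqref{eq:tail}, we can take $h=\chi^{\le D}$ with $D=\lceil4l\sigma^{-2}\log(1/\eta)\rceil$.
\end{proof}

\paragraph{The program.}
Let $\eta=d^{-C_0-5}$, where $C_0$ is the absolute constant in \eqref{eq:moderate} below, and take $D,h,\chi$ from Lemma~\ref{lem:cutoff}. Whatever the value of $C_0$, we have $D=O(\sigma^{-2}\log^2d)\le d^2$ for large $d$. Let $\zeta=d^{-C_1D}$ for a large constant $C_1$. Let $\mathcal Q$ be the set of polynomials $d+b'\cdot x-x^\top A'x$ in which $A'$ is symmetric and all entries of $A'$ and $b'$ lie in $[-2R,2R]$. With $\widehat\E$ denoting the sample average, the algorithm solves
\begin{equation}\label{eq:sdp}
\min_{g\in\mathcal Q}\ \widehat\E[g]\quad\text{subject to}\quad \widehat\E[\mathcal S_g(f)]\ge-2\zeta\|f\|_\co^2\ \ \text{for all $f$ of degree at most $D+2$}.
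\end{equation}
The constraint is a linear matrix inequality in $(A',b')$, of size $d^{O(D)}$.

There are $d^{O(D)}$ monomials of degree at most $2D+6$, and each has second moment $d^{O(D)}$ under $P\le G/\alpha$. For $g\in\mathcal Q$, the absolute values of the coefficients of $\mathcal S_g(f)$ sum to at most $d^{O(D)}\|f\|_\co^2$. By Chebyshev's inequality, $d^{O(D)}$ samples ensure that, with probability $0.99$, all $f$ and $g$ in \eqref{eq:sdp} satisfy
\[
|\widehat\E[g]-\E_P[g]|\le\zeta,\qquad|\widehat\E[\mathcal S_g(f)]-\E_P[\mathcal S_g(f)]|\le\zeta\|f\|_\co^2 .
\]
By Lemma~\ref{lem:stein}, $g^*$ is then feasible, together with a ball of radius $d^{-O(D)}$ around it. So the ellipsoid method finds, in time $d^{O(D)}$, a feasible $g$ with $\widehat\E[g]\le\widehat\E[g^*]+\zeta$. The algorithm outputs the corresponding $G_{A',b'}$. The difference $\Delta=g-g^*$ satisfies
\begin{equation}\label{eq:solution}
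\E_P[\Delta]\le3\zeta,\qquad \E_P[\mathcal S_{g^*}(f)]+\E_P[\Delta f^2]\ge-3\zeta\|f\|_\co^2\quad\text{whenever }\deg f\le D+2 .
\end{equation}

\paragraph{The test polynomial.}
Assume $\Delta\ne0$, and let $q=\Delta/\|\Delta\|_2$. We construct an $f$ that is tiny outside $K$ and favors the region where $q$ is negative. By Fact~\ref{fact:poly}(a,d) and $P\le G/\alpha$, there are constants $0<c_2\le1\le C_2$, depending only on $\alpha$, with $\E_P[q^2]\ge c_2$ and $|\E_P[q^3]|\le C_2$. Put
\[
\tau=c_2/C_2,\qquad \kappa=\tau c_2,\qquad f=(1-\tau q)h,\qquad\psi=q(1-\tau q)^2 .
\]
Then $qf^2=\psi h^2$, the norm $\|\psi\|_2$ is bounded by an absolute constant, and
\begin{equation}\label{eq:psi}
\E_P[\psi]=\E_P[q]-2\tau\E_P[q^2]+\tau^2\E_P[q^3]\le\E_P[q]-\kappa .
\end{equation}

We have $\|h\|_2\le2$, $\|x_i\|_2=O(1)$, $\|g^*\|_2=O(d)$ and $D\le d^2$. A bounded number of applications of Fact~\ref{fact:poly}(b,c) therefore gives an absolute constant $C_0$ such that, for large $d$,
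\begin{equation}\label{eq:moderate}
\|f\|_2,\quad\|\psi(h+\chi)\|_2,\quad\|(1-\tau q)(2x\cdot\nabla f+g^*f)\|_2\ \le\ \tfrac\alpha2\,d^{C_0}.
\end{equation}
Expand $f$ in the orthonormal basis $H_J(A^{1/2}(x-\mu))$ of $L^2(G)$. Only $d^{O(D)}$ basis elements occur, and each has coefficients of size $d^{O(D)}$. Hence $\|f\|_\co\le d^{O(D)}$, with an exponent that does not depend on $C_1$. We fix $C_1$ so that $3\zeta(1+\|f\|_\co^2)\le d^{-5}$.

\paragraph{Conclusion.}
Lemma~\ref{lem:cutoff} gives $\|\ind_{K^c}h\|_2\le2\eta$. By Lemma~\ref{lem:stein}, Cauchy--Schwarz and \eqref{eq:moderate},
\[
\E_P[\mathcal S_{g^*}(f)]\le\tfrac1\alpha\|\ind_{K^c}h\|_2\,\|(1-\tau q)(2x\cdot\nabla f+g^*f)\|_2\le d^{-5}.
\]
Next, write $h^2-1=(h-\chi)(h+\chi)-(1-\chi^2)$ and use $(1-\chi^2)^2\le2(1-\chi)$. This gives
\[
|\E_P[\psi(h^2-1)]|\le\tfrac1\alpha\Big(\eta\,\|\psi(h+\chi)\|_2+\|\psi\|_2\sqrt{12\delta+2\eta}\Big)\le\kappa/2,
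\]
provided that $\delta$ is small in terms of $\alpha$. Together with \eqref{eq:psi}, we obtain
\[
\E_P[\Delta f^2]=\|\Delta\|_2\,\E_P[\psi h^2]\le\E_P[\Delta]-\tfrac\kappa2\|\Delta\|_2 .
\]
Substituting into \eqref{eq:solution} yields $\frac\kappa2\|\Delta\|_2\le d^{-5}+3\zeta(1+\|f\|_\co^2)\le2d^{-5}$. Finally,
\[
\|\Delta\|_2^2\ge\Var_G[\Delta]=2\|\Sigma^{1/2}(A'-A)\Sigma^{1/2}\|_\fr^2+\big|\Sigma^{1/2}\big(b'-b-2(A'-A)\mu\big)\big|^2 .
\]
So $\|A'-A\|_\fr+|b'-b|=O(d^{-5})$, and Fact~\ref{fact:param} completes the proof. \qed

\section{Proof of Proposition~\ref{prop:refine}}\label{sec:refine}

We construct an explicit set $S$ of constant mass that is almost contained in $K$. Let $P=G|_K$, $a=G(K)$ and $\eta=(\eps/d)^2$. Choose coordinates in which the given estimate is $\gamma$. Then $G=G_{A,b}$ with $\|A-I\|_\fr+|b|=O(d^{-4})$. Let $B$ be the ball of radius $d$ about the origin. On $B$ we have $dG/d\gamma=1+o(1)$. Moreover $G(B^c)\le e^{-\Omega(d^2)}\le\eta^2$, since $\eps\ge4^{-d}$.

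\paragraph{A smoothed density.}
Let $f=\ind_B\cdot dP/d\gamma$ and $F=W_\sigma f$. Since $af=(1+o(1))\ind_{K\cap B}$ and $K$ is convex,
\begin{equation}\label{eq:Fupper}
aF\le1.01\ \text{ everywhere},\qquad aF\le0.51\ \text{ on }K^c .
\end{equation}
The laws $\cN(0,A^{-1})$ and $\gamma$ are within total variation distance $o(1)$. So for $X\sim P$ we have $\Pr[X+\sigma Z\notin K\cap B]\le\delta/\alpha+o(1)$. If $\Pr[x+\sigma Z\notin K\cap B]\le0.05$, then $aF(x)\ge0.9$. By Markov's inequality, for $\delta\le\alpha/5000$,
\begin{equation}\label{eq:Flower}
P(aF<0.9)\le0.005 .
\end{equation}

\paragraph{Estimating it.}
By \eqref{eq:tail}, $\|F-F^{\le D}\|_{L^2(\gamma)}\le\eta/2$ for some $D=O(\sigma^{-2}\log(d/\eps))\le d^3$. Let $\omega$ be the density of $\cN(0,(1+\sigma^2)I)$ with respect to $\gamma$. By \eqref{eq:hermite},
\[
\E_\gamma[H_JF]=\rho^{|J|}\,\E_{X\sim P}\big[\ind_B(X)\,\omega(X)\,H_J(\rho X)\big].
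\]
For $|J|\le D$ and $x\in B$ we have $|H_J(\rho x)|\le d^{O(D)}$. Also
\[
\E_P[\ind_B\,\omega^2]\le\tfrac2\alpha\E_\gamma[\omega^2]=\tfrac2\alpha(1-\sigma^4)^{-d/2}=e^{O(1+\sigma^4d)}.
\]
Estimate each of these $d^{O(D)}$ coefficients by its sample average. With $d^{O(D)}e^{O(\sigma^4d)}$ samples we obtain, with probability $0.99$, a polynomial $\hat F$ such that $\|\hat F-F\|_{L^2(\gamma)}\le\eta$. The set $\mathcal E=\{|\hat F-F|>0.01\}$ then has $G(\mathcal E)\le2\gamma(\mathcal E)+G(B^c)=O(\eta^2)$.

\paragraph{Thresholding.}
Let $\mathcal G=\{aF\ge0.9\}\setminus\mathcal E$. By \eqref{eq:Fupper} and \eqref{eq:Flower}, $P(\mathcal G)\ge0.99$ and $a\hat F\in[0.89,1.02]$ on $\mathcal G$. Draw a fresh sample $X_0\sim P$, which lies in $\mathcal G$ with probability at least $0.99$, and define
\[
S=\{x:\hat F(x)\ge\tfrac34\hat F(X_0)\}.
\]
In terms of $a\hat F$, the threshold lies in $[0.66,0.77]$. Hence $S\supseteq\mathcal G$, so $P(S)\ge0.99$ and $G(S)\ge0.99\alpha$. Outside $K\cup\mathcal E$ we have $a\hat F\le0.52$, so $S\setminus K\subseteq\mathcal E$.

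Fresh samples from $P$ that land in $S$ have law $G|_{S\cap K}$. Its total variation distance from $G|_S$ is $G(S\setminus K)/G(S)=O(\eta^2)$. Run the algorithm of Fact~\ref{fact:known} on these samples, answering membership queries by evaluating $\hat F$. It uses at most $(d/\eps)^3$ samples, so its failure probability is at most $0.01+O(\eta^2(d/\eps)^3)=0.01+o(1)$. The total failure probability is below $0.05$. \qed

\section{Proof of Proposition~\ref{prop:hard}}\label{sec:hard}

In this section hidden constants do not depend on $C$, which is chosen last. By \eqref{eq:params}, we have $C\le r^2\le n$ and $\xi\le1$. We will use the Mills ratio bound $1\le\phi(r)/(r\bar\Phi(r))\le2$, valid for $r\ge1$.

\subsection{The Random Convex Sets}

Write points as $x=(t,z)\in\R\times\R^n$, and let $\beta=(1-\alpha)/300$. Fix a constant $T\ge1$, depending only on $\alpha$, such that the cylinder
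\[
\cZ=\{|t|\le T,\ |z|\le\varrho\},\qquad\text{where }\varrho=\sqrt n+T,
\]
has mass at least $1-2\beta$ under both $\cN(\mu_0,I)$ and $\cN(\mu_1,I)$. Define the \emph{depth} $v(z)=r^2(1-|z|/\varrho)$, which is a concave function of $z$, and the shell $\cB=\{x\in\cZ:v(z)\le V\}$. By \eqref{eq:params}, $\varrho V/r^2\ge r$. Since $\E|z|\ge\sqrt n-1$, Gaussian concentration gives, under either Gaussian,
\begin{equation}\label{eq:shell}
\Pr[x\in\cZ\setminus\cB]\le\Pr\big[|z|<\sqrt n+T-r\big]\le e^{-r^2/8}.
\end{equation}

Let $Q=[-T,T]\times[0,V]$. A \emph{profile} is a $C^2$ function $\varphi(t,v)$ on $Q$ that is nonnegative, concave, nondecreasing in $v$, and satisfies $|\nabla\varphi|\le4$. We extend it to $\R^2$ as the infimum of its tangent planes. The extension is concave, nondecreasing in $v$, and $4$-Lipschitz. For $g\in\R^n$, let
\[
C_g=\Big\{(t,z):\ g\cdot z\le\varrho\Big(r+\frac{\varphi(t,v(z))}r\Big)\Big\}.
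\]
The right-hand side of the inequality is concave in $(t,z)$, so $C_g$ is convex. Let $\Pi$ be a Poisson process on $\R^n$ whose intensity is $M$ times the standard Gaussian measure, where $M=\lambda/\bar\Phi(r)$. The random set associated with $\varphi$ is
\[
K=\cZ\cap\bigcap_{g\in\Pi}C_g .
\]
It is convex and contains a neighborhood of the origin.

Take $x\in\cZ$ with $z\ne0$, and write $\hat z=z/|z|$ and $v=v(z)$. Since $|z|=\varrho(1-v/r^2)$, we have $x\notin C_g$ if and only if $g\cdot\hat z>\theta(x)$, where
\begin{equation}\label{eq:theta}
\theta(x)=r+\frac{y(t,v)}r,\qquad y(t,v)=\frac{\varphi(t,v)+v}{1-v/r^2}\ge0 .
\end{equation}
Therefore, with $\Lambda(y)=\bar\Phi(r+y/r)/\bar\Phi(r)$,
\begin{equation}\label{eq:survive}
\Pr[x\in K]=\exp\big(-\lambda\Lambda(y(t,v))\big)\ge1-\lambda .
\end{equation}

The main step is to find two profiles whose survival probabilities differ by exactly the factor $e^{-\xi t}$ on the shell.

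\begin{claim}\label{cl:profiles}
There are profiles $\varphi_0,\varphi_1$ whose associated functions $y_0,y_1$ in \eqref{eq:theta} satisfy $\lambda\Lambda(y_1)=\lambda\Lambda(y_0)+\xi t$ on $Q$.
\end{claim}

\begin{proof}
Let $\|\cdot\|_{C^2}$ be the maximum over $Q$ of the absolute values of a function and its partial derivatives of order at most two. Take
\[
\varphi_0(t,v)=3-t^2/T^2-e^{-v}.
\]
On $Q$ we have $1\le\varphi_0\le3$, $|\nabla\varphi_0|\le3$, $\partial_v\varphi_0\ge e^{-V}$ and $\nabla^2\varphi_0\preceq-(e^{-V}/T^2)I$. So every $\varphi$ with $\|\varphi-\varphi_0\|_{C^2}\le e^{-V}/(4T^2)$ is a profile. Since $V/r^2\le1/9$, we also have $1\le y_0\le8V$ on $Q$, and $\|y_0\|_{C^2}=O(V)$.

On the interval $\mathcal I=[0,9V]\subseteq[0,r^2]$,
\[
-\Lambda'(y)=\frac{\phi(r)}{r\bar\Phi(r)}\,e^{-y-y^2/(2r^2)}\ge e^{-14V},
\]
and the first three derivatives of $\Lambda$ are $O(1)$. Hence the first three derivatives of the inverse function $\Lambda^{-1}$ are bounded by $e^{O(V)}$ on $\Lambda(\mathcal I)$. Moreover, $\Lambda(\mathcal I)$ contains every point within distance $e^{-14V}$ of $\Lambda([1,8V])$. For $0\le w\le\xi/\lambda\le e^{-CV}$, we may therefore define on $Q$
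\[
Y_w(t,v)=\Lambda^{-1}\big(\Lambda(y_0(t,v))+wt\big).
\]
By the chain rule, $\partial_wY_w=t\,(\Lambda^{-1})'(\Lambda(y_0)+wt)$ has $C^2$ norm at most $e^{O(V)}$. Let $y_1=Y_{\xi/\lambda}$, which satisfies the required identity. It corresponds under \eqref{eq:theta} to $\varphi_1=\varphi_0+(1-v/r^2)(y_1-y_0)$. Integrating over $w$ gives $\|\varphi_1-\varphi_0\|_{C^2}\le e^{-CV+O(V)}$. For large $C$ this is at most $e^{-V}/(4T^2)$, so $\varphi_1$ is a profile.
\end{proof}

Let $K_\iota$ be the random set associated with $\varphi_\iota$, and let $p_\iota(x)=\ind_\cB(x)\Pr[x\in K_\iota]$. By \eqref{eq:survive} and Claim~\ref{cl:profiles}, for every $x$,
\[
\phi(t-\xi)\,p_1(x)=e^{-\xi^2/2}\,\phi(t)\,p_0(x).
\]
Consequently, drawing $x\sim\cN(\mu_\iota,I)$ and retaining it with probability $p_\iota(x)$ produces the \emph{same} distribution $\bar P$ for $\iota=0$ and $\iota=1$. From now on we fix $\iota$, drop it from the notation, and write $G=\cN(\mu_\iota,I)$.

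\subsection{Indistinguishability}

For Item 2, it suffices to show that $d_{\rm TV}(\mathcal D_\iota,\bar P^{\otimes m})\le0.02$. Let $x_1,x_2,\dots$ be i.i.d.\ from $G$ and independent of $K$. Give $x_i$ the \emph{true label} $\ind_K(x_i)$. Also give it an \emph{ideal label}, which equals $1$ with probability $p(x_i)$, independently over $i$ given the points. The first $m$ points with true label $1$ have law $\mathcal D_\iota$, and the first $m$ points with ideal label $1$ have law $\bar P^{\otimes m}$.

By \eqref{eq:shell} and \eqref{eq:survive}, $\E_G[p]\ge1/2$. So, by Markov's inequality, the first $N=200m$ points include $m$ points with ideal label $1$ with probability at least $0.99$. The following claim thus completes the proof of Item 2.

\begin{claim}
The true and ideal labels of $x_1,\dots,x_N$ can be coupled so that they all agree with probability at least $0.99$.
\end{claim}

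\begin{proof}
Except with probability $Ne^{-r^2/8}+N^2e^{-n/8}$, no point lies in $\cZ\setminus\cB$, and $\hat z_i\cdot\hat z_j\le1/2$ for all $i\ne j$. Here we used \eqref{eq:shell} and the standard bound on the measure of a spherical cap. Condition on such points. Those outside $\cZ$ have both labels equal to $0$.

For $x_i\in\cB$, the true label is $1$ exactly when $\Pi$ avoids the halfspace $U_i=\{g:g\cdot\hat z_i>\theta(x_i)\}$. For $i\neq j$, every $g\in U_i\cap U_j$ satisfies $g\cdot(\hat z_i+\hat z_j)>2r$, and $|\hat z_i+\hat z_j|^2\le3$. So $U_i\cap U_j$ has Gaussian measure at most $e^{-2r^2/3}$.

Let $\mathcal O$ be the set of $g$ that lie in at least two of these halfspaces. For each $i$, form a process on $U_i$ by using $\Pi$ on $U_i\setminus\mathcal O$ and a fresh independent copy of $\Pi$ on $U_i\cap\mathcal O$. The sets $U_i\setminus\mathcal O$ are disjoint, so these processes are independent. The $i$-th one is empty with probability $p(x_i)$, and we let this event define the ideal label. The labels can differ only if, for some $i$, either $\Pi$ or the $i$-th fresh copy has a point in $U_i\cap\mathcal O$. Since $M\le6re^{r^2/2}$, this has probability at most $2N^2Me^{-2r^2/3}\le12N^2re^{-r^2/6}$.

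Finally, $N\le200e^{r^2/C}$ and $n\ge r^2\ge C$, so the three error terms add up to at most $0.01$ for large $C$.
\end{proof}

\subsection{Mass and Surface Area}

It remains to prove Item 1. By \eqref{eq:survive}, $\E[G(K^c)]\le2\beta+\lambda\le3\beta$ for large $C$. By Markov's inequality, $G(K)\ge\alpha$ with probability at least $0.99$.

For the surface area, let $\eta\to0$ with everything else fixed. The variables $t$ and $|z|$ have densities bounded by an absolute constant, so $G(\cZ^\eta\setminus\cZ)=O(\eta)$. The points with $|z|<2\eta$ have mass $o(\eta)$. Now fix $x\in\cZ$ with $|z|\ge2\eta$, and let $\theta=\theta(x)\ge r$. The function $\varrho(r+\varphi(t,v(z))/r)$ has Lipschitz constant $\ell\le4\varrho/r+4r=O(\sqrt n)$. If $x\in K^\eta\setminus K$, then some $g\in\Pi$ satisfies
\[
0<|z|(g\cdot\hat z-\theta)\le\eta(|g|+\ell).
\]
Let $g^\perp$ be the component of $g$ orthogonal to $z$. Since $|g|\le g\cdot\hat z+|g^\perp|$, this implies
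\[
0<g\cdot\hat z-\theta\le2\eta\,(\theta+|g^\perp|+\ell)/|z| .
\]
For a standard Gaussian $g$, the variables $g\cdot\hat z$ and $g^\perp$ are independent. So the expected number of such $g\in\Pi$ is at most
\[
M\phi(\theta)\,\frac{2\eta(\theta+\sqrt n+\ell)}{|z|}=O\Big(\frac{\eta\,M\phi(r)\sqrt n}{|z|}\Big)=O\Big(\frac{\eta\,\lambda r\sqrt n}{|z|}\Big),
\]
where we used $\theta\phi(\theta)\le r\phi(r)$ and $r\le\sqrt n$. As $\E[1/|z|]=O(1/\sqrt n)$, we conclude that $\E[G(K^\eta\setminus K)]=O(\eta(1+\lambda r))$ for small $\eta$. By Fatou's lemma, the expected surface area of $K$ is $O(1+\lambda r)$. By Markov's inequality, it is at most $C(1+\lambda r)$ with probability at least $0.99$. \qed

\begin{thebibliography}{LSSW26}
\small
\bibitem[Bal93]{Bal93} K.~Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.}, 1993.
\bibitem[CDN$^+$24]{CDN24} X.~Chen, A.~De, S.~Nadimpalli, R.~A. Servedio, and E.~Waingarten. Lower bounds for convexity testing. arXiv:2410.17958, 2024.
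\bibitem[Coh91]{Coh91} A.~C. Cohen. \emph{Truncated and Censored Samples: Theory and Applications}. Marcel Dekker, 1991.
\bibitem[CW01]{CW01} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 2001.
\bibitem[DGTZ18]{DGTZ18} C.~Daskalakis, T.~Gouleakis, C.~Tzamos, and M.~Zampetakis. Efficient statistics, in high dimensions, from truncated samples. In \emph{FOCS}, 2018.
\bibitem[DKPZ24]{DKPZ24} I.~Diakonikolas, D.~M. Kane, T.~Pittas, and N.~Zarifis. Statistical query lower bounds for learning truncated Gaussians. In \emph{COLT}, 2024.
\bibitem[DNS22]{DNS22} A.~De, S.~Nadimpalli, and R.~A. Servedio. Convex influences. In \emph{ITCS}, 2022.
\bibitem[DNS23]{DNS23} A.~De, S.~Nadimpalli, and R.~A. Servedio. Testing convex truncation. In \emph{SODA}, 2023. Full version: arXiv:2305.03146.
\bibitem[Eld11]{Eld11} R.~Eldan. A polynomial number of random points does not determine the volume of a convex body. \emph{Discrete Comput. Geom.}, 2011.
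\bibitem[Fel71]{Fel71} W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II. Wiley, 2nd edition, 1971.
\bibitem[FGS25]{FGS25} A.~Fischer, R.~E. Gaunt, and Y.~Swan. Stein's method of moments for truncated multivariate distributions. arXiv:2312.09344.
\bibitem[KOS08]{KOS08} A.~Klivans, R.~O'Donnell, and R.~A. Servedio. Learning geometric concepts via Gaussian surface area. In \emph{FOCS}, 2008.
\bibitem[KTZ19]{KTZ19} V.~Kontonis, C.~Tzamos, and M.~Zampetakis. Efficient truncated statistics with unknown truncation. In \emph{FOCS}, 2019.
\bibitem[LKW22]{LKW22} S.~Liu, T.~Kanamori, and D.~J. Williams. Estimating density models with truncation boundaries using score matching. \emph{J. Mach. Learn. Res.}, 2022.
\bibitem[LMZ24]{LMZ24} J.~H. Lee, A.~Mehrotra, and M.~Zampetakis. Efficient statistics with unknown truncation, polynomial time algorithms, beyond Gaussians. In \emph{FOCS}, 2024.
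\bibitem[LP15]{LP15} J.-B. Lasserre and M.~Putinar. Reconstruction of algebraic-exponential data from moments. arXiv:1401.6831.
\bibitem[LSSW26]{LSSW26} H.~Liu, D.~N. Sridharan, D.~Steurer, and M.~Wiedmer. Fast algorithms for learning a Gaussian under halfspace truncation with optimal sample complexity. arXiv:2606.27298, 2026.
\bibitem[Naz03]{Naz03} F.~Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. In \emph{Geometric Aspects of Functional Analysis}, 2003.
\bibitem[NP25]{NP25} S.~Nadimpalli and C.~Pascale. On the maximal Gaussian perimeter of convex sets, revisited. arXiv:2508.20079, 2025.
\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[VW26]{VW26} A.~V\'ari-Kakas and M.~Wiedmer. A general approach to polynomial-time truncated learning via low-degree moments. arXiv:2612.08812, 2026.
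\end{thebibliography}

\appendix
\section{Additional Preliminaries}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:param}]
Write $G=\cN(\mu,\Sigma)$ and $G'=\cN(\mu',\Sigma')$. The accuracy of $G'$ is within a factor $R$ of $\max\{|\mu'-\mu|,\|\Sigma'-\Sigma\|_\fr\}$. The map $(A,b)\mapsto(A^{-1},A^{-1}b)$ exchanges the two parametrizations. By the identity $A'^{-1}-A^{-1}=A'^{-1}(A-A')A^{-1}$, it is $O_R(1)$-Lipschitz, in the Frobenius and Euclidean norms, on balls of radius $1/(2R)$ about $(A,b)$ and $(\Sigma,\mu)$. This proves both claims about accuracy. Finally, an $\eta$-accurate estimate with $\eta\le1/2$ has KL divergence $O(\eta^2)$ from $G$, by the closed formula for Gaussians. Pinsker's inequality gives the total variation bound.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:precond}]
Let $\hat m$ and $\hat C$ be the empirical mean and covariance, and use the map $x\mapsto\hat C^{-1/2}(x-\hat m)$. By convexity $\hat m\in K$, so the image of $K$ contains $0$. An affine change of the input alters the outcome only by an orthogonal map, so we may assume $G=\gamma$.

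Let $m$ and $C$ be the mean and covariance of $P=\gamma|_K$. By Cauchy--Schwarz, $|\E_Pf-\E_\gamma f|\le\sqrt{\Var_\gamma[f]/\alpha}$. Taking linear and quadratic $f$ gives $|m|=O(1)$ and $\|C-I\|_\fr=O(1)$. Every one-dimensional marginal of $P$ has density at most $1/\alpha$, so $C\succeq(\alpha^2/12)I$. The coordinates have fourth moments $O(1)$ under $P$. By Chebyshev's inequality, $O(d^2)$ samples give $|\hat m-m|\le1$ and $\|\hat C-C\|_\fr\le\alpha^2/24$ with probability $0.99$. The image of $\gamma$ is $G_{A,b}$ with $A=\hat C$ and $b=-\hat C^{1/2}\hat m$, and the claimed bounds follow.
\end{proof}

\end{document}
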